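\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\p}{\partial}

\begin{document}

\title[Michael--Simon inequality and bounded Ricci curvature]{Michael--Simon inequality on hypersurfaces in manifolds of bounded Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Michael--Simon Sobolev inequality, in its original $L^1$ form, on every immersed hypersurface of a non-collapsed manifold with bounded Ricci curvature. The constant depends only on the dimension, the Ricci bound and the lower volume bound. Nothing is assumed about the sectional curvature of the manifold, or about the area, stability or embeddedness of the hypersurface. In Ricci-flat manifolds of Euclidean volume growth the inequality holds without a lower order term. As applications, we obtain the isoperimetric inequality for all minimal hypersurfaces, and a Minkowski inequality for all closed hypersurfaces, in these manifolds. When the Ricci curvature is only nonnegative, we obtain the inequality with an additional term defined by the scalar curvature.
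\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be an $n$-dimensional submanifold of Euclidean space, possibly with boundary, and let $H$ be its mean curvature vector. Michael--Simon \cite{MS} and Allard \cite{Al} proved that
\begin{equation}\label{MS}
\left(\int_Mf^{\frac n{n-1}}\right)^{\frac{n-1}n}\le\Theta\left(\int_M\big(|\nabla f|+|H|f\big)+\int_{\p M}f\right)
\end{equation}
for every Lipschitz function $f\ge0$ with compact support, where $\Theta$ depends only on the dimensions. For minimal $M$, \eqref{MS} is equivalent to the isoperimetric inequality, and it underlies the De Giorgi--Nash--Moser theory on $M$ (see \cite{BG}). Brendle \cite{Br1} found the sharp constant in codimension at most two.

The known Riemannian versions of \eqref{MS} restrict sectional curvatures. Hoffman--Spruck \cite{HS} assumed an upper bound on the sectional curvature and a lower bound on the injectivity radius. Brendle \cite{Br2} assumed nonnegative sectional curvature and Euclidean volume growth. Wang \cite{Wa}, Ma--Wu \cite{MW} and Kwong--Lee--Ricci \cite{KLR} relaxed Brendle's hypothesis to nonnegative intermediate Ricci curvature. These results give no uniform constant for non-collapsed Einstein manifolds, whose sectional curvatures are not bounded from either side. Moreover, a Ricci-flat $(n+1)$-manifold with nonnegative $(n-1)$-Ricci curvature is flat.

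Under hypotheses on the Ricci curvature, the results so far restrict the hypersurface or weaken the inequality. Ding \cite{Di} proved \eqref{MS}, together with a Neumann--Poincar\'e inequality, on minimal graphs over non-collapsed balls with Ricci curvature bounded below, and on area-minimizing hypersurfaces in almost Euclidean balls. His argument depends on the minimizing property. For nonnegative Ricci curvature and Euclidean volume growth, Benatti--Fogagnolo--Mazzieri \cite{BFM} bounded the total mean curvature of a closed boundary from below by the area of its outward minimizing hull, which may be much smaller than its own area. In the same setting, Deng \cite{De} recently proved the $L^2$ analogue of \eqref{MS} on closed embedded hypersurfaces. The $L^2$ inequality follows from \eqref{MS}, but it does not yield the isoperimetric inequality. Deng points out that the $L^1$ form is the natural one when a boundary is present.

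Our main result is the $L^1$ inequality on arbitrary hypersurfaces under a two-sided Ricci bound. In all statements, $N$ is a complete smooth Riemannian manifold of dimension $n+1$, $M$ is a smooth immersed hypersurface of $N$, possibly with boundary, and $f\ge0$ is a Lipschitz function on $M$ with compact support.

\begin{theorem}\label{main}
For $n\ge3$, $\kappa\ge0$ and $v>0$, there is a constant $\Theta$ depending only on $n,\kappa,v$ with the following property. Suppose that
\[
|\Ric|\le n\kappa^2\ \text{ on }B_1(x)\qquad\text{and}\qquad\cH^{n+1}(B_1(x))\ge v
\]
for each point $x$ of the support of $f$. Then
\begin{equation}\label{MSloc}
\left(\int_Mf^{\frac n{n-1}}\right)^{\frac{n-1}n}\le\Theta\left(\int_M\big(|\nabla f|+|H|f+f\big)+\int_{\p M}f\right).
\end{equation}
\end{theorem}

For $n=2$ the Ricci curvature controls the sectional curvature, and one is in the setting of \cite{HS}. The volume hypothesis cannot be dropped, as a small flat torus $T^n\times\{0\}\subset T^n\times\R$ shows. The restriction to codimension one is also necessary, because the Eguchi--Hanson space \cite{EH} contains a closed minimal surface and can be scaled down.

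On manifolds of Euclidean volume growth, that is,
\begin{equation}\label{EVG}
\cH^{n+1}(B_r(x))\ge vr^{n+1}\qquad\text{for all }x\in N,\ r>0,
\end{equation}
we recover the Euclidean form of the inequality.

\begin{theorem}\label{global}
Let $N$ satisfy \eqref{EVG} and one of the following conditions:
\begin{enumerate}
\item[(i)] $n\ge3$ and $N$ is Ricci-flat;
\item[(ii)] $n\ge4$ and $0\le\Ric\le K\,d(p,\cdot)^{-2}$ for some $p\in N$ and $K\geq0$.
\end{enumerate}
Then \eqref{MS} holds on every hypersurface of $N$, with $\Theta$ depending only on $n,v$ and, in case {\rm(ii)}, on $K$.
\end{theorem}

The choice $f=1$ gives two geometric consequences.

\begin{corollary}\label{iso}
Let $N$ be as in Theorem \ref{global}. Every compact minimal hypersurface $M$ with boundary satisfies
\[
\big(\cH^n(M)\big)^{\frac{n-1}n}\le\Theta\,\cH^{n-1}(\p M),
\]
and every closed hypersurface $M$ satisfies
\[
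\big(\cH^n(M)\big)^{\frac{n-1}n}\le\Theta\int_M|H|.
\]
\end{corollary}

For a general manifold of nonnegative Ricci curvature, put
\[
\ell(x)=\sup\{r>0:\ \mathrm{Scal}\le r^{-2}\text{ on }B_r(x)\}\in(0,\infty].
\]

\begin{theorem}\label{scal}
If $n\ge3$, $\Ric\ge0$ and \eqref{EVG} holds, then \eqref{MS} holds with $|H|$ replaced by $|H|+\ell^{-1}$, and with $\Theta$ depending only on $n,v$.
\end{theorem}

We do not know whether the term $\ell^{-1}$ can always be removed, so the $L^1$ inequality under a one-sided Ricci bound is not settled here. The upper bound on the Ricci curvature is used only through the codimension four estimate for the set where the harmonic radius is small. This estimate is due to Cheeger--Naber \cite{CN}, Jiang--Naber \cite{JN} and Cheeger--Jiang--Naber \cite{CJN}. Theorem \ref{general} below assumes only that estimate, non-collapsing and a lower Ricci bound.

Let us describe the proof. As in the Alexandrov--Bakelman--Pucci (ABP) method of Cabr\'e \cite{Ca} and Brendle \cite{Br1}, we solve a Neumann problem on a domain of $M$. The ABP argument works near any point where the solution $u$ is almost minimal and the harmonic radius of $N$ is not too small. The difficulty is that all almost minimal points might lie in the high curvature region of $N$, where $M$ may have arbitrarily many sheets. We exclude this in two steps.

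In \S3, we show that a bounded subsolution of a degenerate elliptic equation cannot be concentrated in that region. The equation says that the Hessian has nonnegative trace on some hyperplane; see Harvey--Lawson \cite{HL} for such operators, and White \cite{Wh} for a related maximum principle for sets. We replace the subsolution by its least superharmonic majorant. The Hessian of the majorant has at most one uncontrolled eigenvalue, so the integrated Bochner formula controls the others through the Ricci curvature alone. This is where codimension one enters. The computation is a diffuse version of the use of Reilly's formula \cite{Re} by Choi--Wang \cite{CW}. An obstacle problem is also combined with Bochner's formula in \cite{De}, where the area measure is the source term. Our estimate does not involve the area of $M$.

In \S4, we show that if no good point exists, then a sup-convolution of a rescaling of $-u$ is such a subsolution. The mean curvature and the boundary do not appear in its equation, because all test functions have small gradient at the original scale. Differential inequalities that hold only for small gradients were exploited by Savin \cite{Sa}. The results stated above are deduced in \S5.

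\section{Preliminary}

From now on $n\ge3$ and $m=n+1$. We write $g$ and $D$ for the metric and the connection of $N$, and $\nabla$ for the connection of a hypersurface. Volume elements are omitted from integrals.

For a symmetric bilinear form $S$ on $T_xN$ with eigenvalues $\lambda_1\le\dots\le\lambda_m$, set
\[
\cP(S)=\lambda_2+\dots+\lambda_m=\max\{\tr_TS:\ T\subset T_xN\text{ is a hyperplane}\}.
\]
The function $\cP$ is nondecreasing in $S$. A function is \emph{semiconvex} if, in local coordinates, it is the sum of a convex function and a smooth one. Such a function is twice differentiable almost everywhere.

The \emph{harmonic radius} $\varrho(x)\in(0,\infty]$ is the supremum of all $r$ such that $B_r(x)$ carries harmonic coordinates with
\[
\|(g_{ij})-(\delta_{ij})\|_{C^0}+r\|\p g\|_{C^0}+r^{7/4}[\p g]_{C^{3/4}}\le10^{-3}.
\]
Restricting charts to smaller balls shows that $\varrho$ is $1$-Lipschitz, unless it is identically $\infty$. We put
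\[
Z_\sigma=\{x\in N:\ \varrho(x)\le\sigma\}.
\]

\begin{theorem}[\cite{CN,JN,CJN}]\label{codim4}
If $|\Ric|\le n\kappa^2R^{-2}$ on $B_{2R}(x)$ and $\cH^m(B_R(x))\ge vR^m$, then
\[
\cH^m(Z_\sigma\cap B_R(x))\le C(n,\kappa,v)\,\sigma^4R^{m-4}\qquad\text{for }0<\sigma\le R.
\]
\end{theorem}

This is the volume estimate \cite[Theorem 1.7]{CJN} for the $(m-4)$-th quantitative stratum, combined with the $\epsilon$-regularity theorem \cite[Theorem 6.1]{CN}. Under a two-sided Ricci bound, elliptic regularity makes the $C^1$ and $C^{1,3/4}$ harmonic radii comparable.

We also use Anderson's compactness theorem \cite{An} (see also \cite[Chapter 11]{Pe}) in the following local form.

\begin{theorem}\label{compact}
Let $\sigma>0$, and let $\cK_j\subset(N_j,g_j)$ be compact sets on which $\varrho\ge\sigma$, each covered by a fixed number of balls of radius $\sigma/10$. After passing to a subsequence, there are a smooth manifold $\Omega$ with a $C^{1,3/4}$ metric $g_\infty$, a compact set $\cK\subset\Omega$ and open embeddings $\iota_j:\Omega\to N_j$ such that $\cK_j\subset\iota_j(\cK)$ and $\iota_j^*g_j\to g_\infty$ in $C^1_{\rm loc}$.
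\end{theorem}

Finally, suppose that for some $y\in N$ and $A\ge1$,
\begin{equation}\label{H1}
\Ric\ge-A^{-2}\text{ on }B_{10A}(y),\qquad\p B_{10A}(y)\ne\emptyset,\qquad\cH^m(B_{10A}(y))\ge vA^m.
\end{equation}
Let $z\in B_{2A}(y)$ and $r\le2A$. With constants depending only on $n,v$, the volume of $B_r(z)$ is comparable to $r^m$, and the Neumann--Poincar\'e inequality and the Sobolev inequality
\begin{equation}\label{Sob}
\|\psi\|_{L^{m/(m-1)}}\le C\int|D\psi|,\qquad\psi\in W_0^{1,1}(B_r(z)),
\end{equation}
hold on $B_r(z)$; see \cite{SC}. By Bochner's formula and the mean value inequality,
\begin{equation}\label{harm}
\sup_{B_{r/2}(z)}|Dw_0|^2\le Cr^{-m}\int_{B_r(z)}|Dw_0|^2\qquad\text{if }\Delta w_0=0\text{ on }B_r(z).
\end{equation}
If $w_1\in W_0^{1,2}(B_r(z))$ solves $-\Delta w_1=\mu\ge0$, then
\begin{equation}\label{Stam}
\int_{B_r(z)}|Dw_1|\le Cr\int_{B_r(z)}\mu.
\end{equation}
Indeed, testing with $\min\{w_1,t\}$ gives $\int_{\{w_1<t\}}|Dw_1|^2\le t\int\mu$. Together with \eqref{Sob}, this yields $\cH^m(\{|Dw_1|>t\})\le C(t^{-1}\int\mu)^{m/(m-1)}$, and \eqref{Stam} follows by integration in $t$.

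\section{Subsolutions supported in the high curvature region}

In this section we assume \eqref{H1} and
\begin{equation}\label{H2}
\cH^m(Z_\sigma\cap B_R(y))\le\Lambda\sigma^4R^{m-4}\qquad\text{for }0<\sigma\le R\le10A.
\end{equation}
We write $B_r=B_r(y)$. The letter $C$ denotes constants depending only on $n,v,\Lambda$; in particular, they do not depend on $A$.

\begin{theorem}\label{Liou}
There are constants $A\ge1$ and $\sigma_0,\tau\in(0,\frac12)$, depending only on $n,v,\Lambda$, with the following property. Assume \eqref{H1}, \eqref{H2} and $\varrho(y)\ge1$. Let $f:N\to[0,1]$ be a semiconvex function with compact support in $Z_3\cap B_A$ such that
\begin{equation}\label{sub}
\cP(D^2f)\ge-\tau(1+|Df|)\qquad\text{a.e. on }\{f>0\}\cap B_{A/2}\setminus Z_{\sigma_0}.
\end{equation}
Then $f(y)<\frac12$.
\end{theorem}

The large constant $A$ will be chosen at the end of the section. We set $\tau=A^{-m/2}$, and we choose $\sigma_0$ in terms of $A$ in Lemma \ref{cover}. Let $\zeta=\min\{1,(2-\varrho/3)_+\}$. This function equals $1$ on $Z_3$, vanishes outside $Z_6$, and satisfies $|D\zeta|\le1$.

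Let $w$ minimize $\int|Dw|^2$ among all $w\in W_0^{1,2}(B_{2A})$ with $w\ge f$. Since $f$ is semiconvex, $\Delta f$ is bounded from below. By the standard theory of the obstacle problem \cite{KS}, the function
\[
\mu=-\Delta w
\]
is nonnegative and bounded, $w\in W^{2,q}_{\rm loc}$ for all $q<\infty$, and $0\le w\le1$. Moreover, $\mu=0$ almost everywhere outside $\{w=f>0\}$. The bound on $\mu$ depends on $f$ and will be used only qualitatively. At almost every point of $\{w=f\}$ we have $Dw=Df$ and $D^2w\ge D^2f$. Hence \eqref{sub} gives
\begin{equation}\label{subw}
\mu\,\cP(D^2w)\ge-\tau\mu(1+|Dw|)\qquad\text{a.e. on }B_{A/2}\setminus Z_{\sigma_0}.
\end{equation}

\begin{lemma}\label{energy}
We have
\begin{equation}\label{en1}
\int_{B_{2A}}|Dw|^2\le CA^{m-4},
\end{equation}
and for each $z\in\overline{B_A}$,
\begin{equation}\label{en2}
\int_{B_1(z)}d(z,\cdot)^{2-m}|Dw|^2\le C.
\end{equation}
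\end{lemma}

\begin{proof}
The function $\zeta\cdot\min\{1,(2-d(y,\cdot)/A)_+\}$ is a competitor for $w$. Its gradient is bounded by $2$ and vanishes outside $Z_6$, so \eqref{en1} follows from \eqref{H2}.

Let $G$ be the Dirichlet Green function, with pole at the center, of a ball of radius $2$ in the space form of Ricci curvature $-1$. Regard $G$ as a function of $d(z,\cdot)$ and extend it by zero. By Laplacian comparison, $\Delta G\ge-\delta_z$. The function $V=1-(1-w)^2$ takes values in $[0,1]$ and satisfies
\[
-\Delta V=2|Dw|^2+2(1-w)\mu\ge2|Dw|^2.
\]
Thus $2\int G|Dw|^2\le-\int V\Delta G\le V(z)\le1$, which proves \eqref{en2}.
\end{proof}

We have no equation on $Z_{\sigma_0}$, so this set must be cut out. Covering it by balls of a single radius would produce a bounded error. The next lemma uses \eqref{en2} to make the error small.

\begin{lemma}\label{cover}
If $\sigma_0=\sigma_0(n,v,\Lambda,A)$ is small enough, then $Z_{\sigma_0}\cap\overline{B_A}$ is covered by finitely many balls $B_{r_i}(z_i)$ with $r_i\le1$ and
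\begin{equation}\label{cov}
\sum_ir_i^{-2}\int_{B_{3r_i}(z_i)}|Dw|^2\le A^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma_0=2^{-J}$ and $s_k=2^{-k}$ for $3\le k\le J$. Let $\cN_k$ be a maximal $s_k/2$-separated subset of $Z_{\sigma_0}\cap\overline{B_A}$. The balls of radius $s_k/4$ about its points are disjoint and lie in $Z_{2s_k}\cap B_{2A}$. By \eqref{H2},
\begin{equation}\label{count}
\#\cN_k\le CA^{m-4}s_k^{4-m}.
\end{equation}
Assign to each point of $\cN_{k+1}$ a parent in $\cN_k$ at distance less than $s_k/2$. This makes the disjoint union of the $\cN_k$ a forest; we call the elements of $\cN_3$ roots and those of $\cN_J$ leaves. If a leaf $z'$ descends from $z\in\cN_k$, then $B_{s_J/2}(z')\subset B_{s_k}(z)$. For $z\in\cN_k$ put
\[
c(z)=s_k^{-2}\int_{B_{3s_k}(z)}|Dw|^2.
\]

We follow the usual proof of Frostman's lemma. Define $a(z)=c(z)$ for leaves, and
\[
a(z)=\min\Big\{c(z),\sum_{z'\text{ child of }z}a(z')\Big\}
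\]
for the other vertices. Let $a_*$ be the sum of $a$ over the roots. By induction, there is a set of vertices which meets every path from a root to a leaf and on which the sum of $c$ equals $a_*$. The corresponding balls $B_{s_k}(z)$ cover $Z_{\sigma_0}\cap\overline{B_A}$. It remains to show that $a_*\le A^{-2}$.

Give each root $z$ the mass $\nu(z)=a(z)$, and divide the mass of each vertex among its children in proportion to $a$. Then $\nu(z)\le a(z)\le c(z)$ for all $z$, and $\sum_{z\in\cN_k}\nu(z)=a_*$ for each $k$. If $z'$ is a leaf with ancestors $z'_k\in\cN_k$, where $z_J'=z'$, then \eqref{en2} gives
\[
\sum_ks_k^{4-m}\nu(z'_k)\le\sum_ks_k^{2-m}\int_{B_{4s_k}(z')}|Dw|^2\le C.
\]
Multiply by $\nu(z')$ and sum over the leaves. By the Cauchy--Schwarz inequality and \eqref{count},
\[
Ca_*\ge\sum_ks_k^{4-m}\sum_{z\in\cN_k}\nu(z)^2\ge\sum_k\frac{s_k^{4-m}a_*^2}{\#\cN_k}\ge\frac{(J-2)\,a_*^2}{CA^{m-4}}.
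\]
Hence $a_*\le CA^{m-4}/(J-2)$, and we take $J$ large.
\end{proof}

Now set
\[
E(r)=r^{2-m}\int_{B_r}|Dw|^2.
\]
A potential may have most of its energy at small scales. The following lemma shows that \eqref{subw} prevents this.

\begin{lemma}\label{decay}
There are $\delta\in(0,\frac14)$ and $r_0\ge12$, depending only on $n,v,\Lambda$, such that
\[
E(\delta r)\le\tfrac14E(r)+2A^{-2}\qquad\text{for }r_0\le r\le A/2.
\]
\end{lemma}

\begin{proof}
Fix $r\in[12,A/2]$, and put $I=\int_{B_r}|Dw|^2$ and $I_*=I+r^2A^{-2}$.

\emph{Step 1: cut-off functions.} Let $0\le\varphi_0\le1$ equal $1$ on $B_{r/2}$ and vanish outside $B_{3r/4}$, with $|D\varphi_0|\le4/r$. For the balls of Lemma \ref{cover}, define
\[
\varphi_i=\min\Big\{1,\Big(\frac{d(z_i,\cdot)}{r_i}-1\Big)_+\Big\},\qquad
\omega_i=\frac1{r_i}\min\Big\{1,\Big(3-\frac{d(z_i,\cdot)}{r_i}\Big)_+\Big\},
\]
and let $\varphi=\min\{\varphi_0,\min_i\varphi_i\}$ and $\omega=\max\{4/r,\max_i\omega_i\}$. Then $|D\varphi|\le\omega$, and \eqref{subw} holds almost everywhere on $\{\varphi>0\}$. By \eqref{cov},
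\begin{equation}\label{omega}
\int_{B_r}(\omega^2+|D\omega|)|Dw|^2\le Cr^{-2}I_*.
\end{equation}
Since $\mu$ vanishes outside $Z_3$, \eqref{H2} gives
\begin{equation}\label{mass}
\int\varphi_0\mu=\int Dw\cdot D(\zeta\varphi_0)\le CI^{1/2}\big(\cH^m(Z_6\cap B_r)\big)^{1/2}\le Cr^{\frac m2-2}I^{1/2}.
\end{equation}

\emph{Step 2: a Hessian estimate.} Let $e$ be a measurable unit eigenvector field for the least eigenvalue $\lambda_1$ of $D^2w$, and put
\[
S=D^2w+\mu\,e\otimes e.
\]
Since $\lambda_1+\mu=-\cP(D^2w)$, \eqref{subw} shows that on $\{\varphi>0\}$,
\begin{equation}\label{S}
|S|^2=|D^2w|^2-\mu^2-2\mu\,\cP(D^2w)\le|D^2w|^2-\mu^2+2\tau\mu(1+|Dw|).
\end{equation}
Because $\mu\ge0$, we also have $\dv(|Dw|Dw)\le-\mu|Dw|+|S||Dw|$. Therefore
\begin{equation}\label{trace}
\int\psi\mu|Dw|\le\int\psi|S||Dw|+\int|D\psi||Dw|^2
\end{equation}
for every Lipschitz function $\psi\ge0$ with compact support in $B_r$.

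Bochner's formula can be written as
\[
\dv\big(D^2w(Dw,\cdot)+\mu Dw\big)=|D^2w|^2-\mu^2+\Ric(Dw,Dw).
\]
By approximation, it holds for $w$ in the sense of distributions. The vector field on the left has length at most $(|S|+\mu)|Dw|$. We test with $\varphi^2$, and use \eqref{S} and $\tau\le A^{-1}\le\omega$, to get
\[
\int\varphi^2|S|^2\le2\int\varphi\omega|S||Dw|+4\int\varphi\omega\mu|Dw|+\int\varphi^2\omega^2|Dw|^2+2\tau\int\varphi_0\mu.
\]
Apply \eqref{trace} with $\psi=\varphi\omega$ to the second term, noting that $|D\psi|\le\omega^2+|D\omega|$. By \eqref{mass}, the last term is at most $r^{-2}I+C\tau^2r^{m-2}\le Cr^{-2}I_*$. Young's inequality and \eqref{omega} now give
\begin{equation}\label{Hess}
\int\varphi^2|S|^2\le Cr^{-2}I_*.
\end{equation}

\emph{Step 3: higher integrability.} From \eqref{trace} with $\psi=\varphi^2$, \eqref{omega} and \eqref{Hess},
\begin{align*}
\int\big|D(\varphi^2|Dw|^2)\big|&\le2\int\varphi\omega|Dw|^2+2\int\varphi^2(|S|+\mu)|Dw|\\
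&\le6\int\varphi\omega|Dw|^2+4\int\varphi^2|S||Dw|\le Cr^{-1}I_*.
\end{align*}
Put $q=2m/(m-1)$ and $\alpha=(r^{-m}I_*)^{1/2}$. Then \eqref{Sob} yields
\begin{equation}\label{high}
\left(r^{-m}\int(\varphi|Dw|)^q\right)^{1/q}\le C\alpha.
\end{equation}

\emph{Step 4: comparison with a harmonic function.} On $B_{r/2}$ write $w=w_0+w_1$, where $w_0$ is harmonic and $w_1\in W_0^{1,2}(B_{r/2})$. Then $\int_{B_{r/2}}|Dw_0|^2\le I$, so $|Dw_0|\le C\alpha$ on $B_{r/4}$ by \eqref{harm}. With \eqref{high}, \eqref{Stam} and \eqref{mass}, we obtain
\[
\left(r^{-m}\int_{B_{r/4}}(\varphi|Dw_1|)^q\right)^{1/q}\le C\alpha,\qquad r^{-m}\int_{B_{r/2}}|Dw_1|\le\frac{C\alpha}r.
\]
H\"older's inequality gives
\[
\int_{B_{r/4}}\varphi^2|Dw_1|^2\le Cr^{-\frac2{m+1}}I_*.
\]
In $B_{r/4}$ we have $\varphi=1$ outside the balls $B_{2r_i}(z_i)$. By \eqref{cov}, these balls carry Dirichlet energy at most $A^{-2}$. Hence for every $\delta<\frac14$,
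\[
\int_{B_{\delta r}}|Dw|^2\le A^{-2}+C\big(\delta^m+r^{-\frac2{m+1}}\big)\big(I+r^2A^{-2}\big),
\]
with $C$ independent of $\delta$. Choose $\delta$, and then $r_0\ge\max\{12,\delta^{-1}\}$, so that
\[
C\big(\delta^m+r_0^{-\frac2{m+1}}\big)\le\tfrac14\delta^{m-2}.
\]
Since $m\ge4$, multiplication by $(\delta r)^{2-m}$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Liou}]
Take $A=2\delta^{-k}r_0$ with a large integer $k$. By \eqref{en1} and \eqref{Sob},
\[
E(A/2)\le CA^{-2},\qquad\fint_{B_{A/2}}w\le CA^{-1}.
\]
Lemma \ref{decay} gives $E(\delta^iA/2)\le CA^{-2}$ for $0\le i\le k$. By the Poincar\'e inequality, the averages of $w$ over two consecutive balls of this family differ by at most $CA^{-1}$. Using also \eqref{mass} with $r=r_0$, we find
\begin{equation}\label{small}
\int_{B_1}(w+\mu)\le CA^{-1}\log A.
\end{equation}

Suppose that $f(y)\ge\frac12$, so that $w(y)\ge\frac12$. Since $\varrho(y)\ge1$, there are harmonic coordinates $x$ on $B_{3/4}$ with $x(y)=0$. The set $\{|x|\le\frac14\}$ lies in $B_{1/2}$, which does not meet $Z_{\sigma_0}$. For $a\in\R^m$ with $|a|\le\frac1{20}$, the function $w-100|x-a|^2$ is at least $\frac14$ at the origin and is negative on $\{|x|=\frac14\}$. So its maximum over $\{|x|\le\frac14\}$ is attained in the interior. Let $\Gamma$ be the set of all these maximum points. Then $w\ge\frac14$ on $\Gamma$, and the map $x\mapsto x-\frac1{200}\p w$ sends $\Gamma$ onto $\{|a|\le\frac1{20}\}$.

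At almost every point of $\Gamma$, we have $|Dw|\le C$ and $\p^2w\le200\,\mathrm{Id}$, hence $D^2w\le Cg$. We also have $\cP(D^2w)\ge-C$. Where $\mu>0$ this is \eqref{subw}, and where $\mu=0$ it holds because $\cP(D^2w)=-\lambda_1\ge0$. It follows that $\lambda_2,\dots,\lambda_m$ are bounded and that $\lambda_1\ge-\mu-C$. Therefore
\[
0\le\det\big(\mathrm{Id}-\tfrac1{200}\p^2w\big)\le C(1+\mu)\qquad\text{a.e. on }\Gamma.
\]
The area formula applies, since $w\in W^{2,q}_{\rm loc}$ for some $q>m$. It gives
\[
1\le C\int_\Gamma(1+\mu)\le C\int_{B_1}(w+\mu).
\]
This contradicts \eqref{small} once $k$ is large in terms of $n,v,\Lambda$.
\end{proof}

\section{Sobolev inequality on hypersurfaces}

We call a point $x\in N$ \emph{$\Lambda$-admissible} if $\Ric\ge-\Lambda$ on $B_1(x)$, $\cH^m(B_1(x))\ge\Lambda^{-1}$, and
\begin{equation}\label{adm}
\cH^m(Z_\sigma\cap B_R(x))\le\Lambda\sigma^4R^{m-4}\qquad\text{for }0<\sigma\le R\le1.
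\end{equation}

\begin{theorem}\label{general}
If every point of the support of $f$ is $\Lambda$-admissible, then \eqref{MSloc} holds with $\Theta$ depending only on $n,\Lambda$.
\end{theorem}

The main task is the case $f=1$. Let $X:U\to N$ be an immersion of a compact connected $n$-manifold with smooth, possibly empty, boundary, and suppose that all points of $X(U)$ are $\Lambda$-admissible. We write $\varrho(q)$ for $\varrho(X(q))$. Put $b=\sqrt{1+|H|^2}$ and
\[
h=\frac1{\cH^n(U)}\left(\cH^{n-1}(\p U)+\int_Ub\right)\ge1.
\]
With this value of $h$, there is a smooth solution of the Neumann problem
\begin{equation}\label{Neu}
\Delta_Uu=h-b\ \text{ on }U,\qquad\p_\eta u=1\ \text{ on }\p U,\qquad\min_Uu=0,
\end{equation}
where $\eta$ is the outward unit conormal.

\begin{lemma}\label{touch}
Let $q\in U$, and let $\phi$ be a $C^2$ function near $X(q)$ with $|D\phi|<1$ at $X(q)$. If $u-\phi\circ X$ has a local minimum at $q$, then $q\notin\p U$ and
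\[
0\le\Delta_U(u-\phi\circ X)(q)\le h-\tr_{T_qU}D^2\phi.
\]
\end{lemma}

\begin{proof}
At a boundary point we would have $\p_\eta(u-\phi\circ X)>0$, which is impossible at a local minimum. The inequalities follow from $\Delta_U(\phi\circ X)=\tr_{T_qU}D^2\phi+\langle H,D\phi\rangle$ and $b\ge|H|$.
\end{proof}

We now find an almost minimal point of $u$ at which the harmonic radius is at least a fixed multiple of $1/h$.

\begin{lemma}\label{reach}
There is a constant $c=c(n,\Lambda)\in(0,1]$ such that, with $s=c/h$, some point $q\in U$ satisfies
\[
\varrho(q)\ge s\qquad\text{and}\qquad u(q)\le\frac s{100}.
\]
\end{lemma}

\begin{proof}
Otherwise, for each integer $j\ge1$ there are data $N_j,U_j,X_j,h_j,u_j$ such that, with $s_j^*=1/(jh_j)$,
\begin{equation}\label{fail}
u_j>s_j^*/100\qquad\text{wherever }\varrho\ge s_j^*.
\end{equation}

\emph{Step 1: choice of a scale.} Let $\epsilon_j=j^{-1/2}$, with $j$ so large that $2\epsilon_j\le\frac1{100}$. Let $s_j$ be the supremum of all $s\le s_j^*$ for which some point of $U_j$ satisfies $\varrho\ge s$ and $u_j\le\epsilon_js$. A minimum point of $u_j$ shows that $s_j>0$. By compactness, there is $q_j\in U_j$ with $\varrho(q_j)\ge s_j$ and $u_j(q_j)\le\epsilon_js_j$. Moreover,
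\[
u_j\ge2\epsilon_js_j\qquad\text{wherever }\varrho\ge2s_j.
\]
This follows from the maximality of $s_j$ if $2s_j\le s_j^*$, and from \eqref{fail} otherwise.

Multiply the metric of $N_j$ by $s_j^{-2}$, and call the result $g_j$. From now on all quantities refer to $g_j$. Put $y_j=X_j(q_j)$ and $F_j=1-u_j/(2\epsilon_js_j)$. Then
\begin{equation}\label{F}
F_j\le1,\qquad F_j(q_j)\ge\tfrac12,\qquad\varrho(y_j)\ge1,\qquad F_j\le0\ \text{ where }\varrho\ge2.
\end{equation}
Note that $h_js_j/(2\epsilon_j)\le\epsilon_j$. Hence Lemma \ref{touch} becomes the following statement: if $F_j-\phi\circ X_j$ has a local maximum at $q$ and $|D\phi|<1/(2\epsilon_j)$ there, then
\begin{equation}\label{visc}
\tr_{T_qU_j}D^2\phi\ge-\epsilon_j.
\end{equation}

We have $s_j\to0$. By admissibility and the Bishop--Gromov theorem, there is $v=v(n,\Lambda)>0$ such that, for every fixed $A$, conditions \eqref{H1} and \eqref{H2} hold at $y_j$ for large $j$. Let $A,\sigma_0,\tau$ be the constants of Theorem \ref{Liou}. We will construct a function that contradicts that theorem.

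\emph{Step 2: an auxiliary metric.} Apply Theorem \ref{compact} to
\[
\cK_j=\{\varrho\ge\sigma_0/4\}\cap\overline{B_{2A}(y_j)},
\]
and identify $\Omega$ with its image in $N_j$. In the rest of this proof, $C$ may depend on $\Omega$, $\cK$ and $g_\infty$, but not on $j$ or on the small parameter $t>0$. Mollify $g_\infty$ near $\cK$ at the scale $t^{2/3}$, using an even kernel in a fixed finite smooth atlas. Since $g_\infty\in C^{1,3/4}$, we obtain a smooth metric $g'$ such that, for $j\ge j_0(t)$,
\[
|g'-g_j|\le Ct^{7/6},\qquad|D'-D|\le Ct^{1/2},\qquad|\mathrm{Rm}'|\le Ct^{-1/6}
\]
on a fixed neighborhood of $\cK$. Primes refer to $g'$. Consequently, for every hyperplane $T$ and every function $\phi$ that is twice differentiable at its base point,
\begin{equation}\label{change}
\big|\tr_TD^2\phi-\tr'_TD'^2\phi\big|\le Ct^{7/6}|D'^2\phi|+Ct^{1/2}|D\phi|.
\end{equation}

\emph{Step 3: sup-convolution.} On $W_j=\{\varrho>\sigma_0/2\}\cap B_A(y_j)$ define
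\[
f_0(x)=\max\left\{F_j(q)-\frac{d'(x,X_j(q))^2}{2t}:\ q\in U_j,\ X_j(q)\in\cK_j\right\}.
\]
Suppose that $f_0(x)>0$, and let $q$ attain the maximum. Then $d:=d'(x,X_j(q))\le\sqrt{2t}$ and $F_j(q)>0$. For small $t$, it follows that $X_j(q)$ is an interior point of $\cK_j$ and, by \eqref{F}, that $\varrho(x)<3$. By Hessian comparison, $f_1=\max\{f_0,0\}$ is semiconvex on $W_j$, with $D'^2f_1\ge-2g'/t$. Also $f_1\le1$ and $f_1(y_j)\ge\frac12$.

Let $x$ be a point where $f_0$ is positive and twice differentiable, and put $P=D'^2f_0(x)$. We claim that for $j\ge j_1(t)$,
\begin{equation}\label{claim}
\cP(D^2f_0)(x)\ge-\epsilon_j-Ct^{1/6}\big(1+|Df_0|(x)\big).
\end{equation}
If the largest eigenvalue $\lambda$ of $P$ exceeds $4n/t$, then $|P|\le C\lambda$ and $P$ has $g'$-trace at least $\lambda/2$ on some hyperplane. In this case \eqref{claim} follows from \eqref{change}. So we may assume that $|P|\le C/t$.

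Let $q$ and $d$ be as above, and let $z=X_j(q)$. The gradient $D'f_0(x)$ has $g'$-length $d/t\le\sqrt{2/t}$. Let $\gamma$ be a minimizing $g'$-geodesic from $z$ to $x$, and let $\Pi$ be parallel transport along it. Vary $\gamma$ by the exponential of a parallel vector field. The second variation of energy shows that for small $\xi\in T_zN_j$,
\[
d'(\exp'_x\Pi\xi,\exp'_z\xi)^2\le d^2\big(1+Ct^{-1/6}|\xi|^2\big).
\]
Thus, if $q'$ is near $q$ and $X_j(q')=\exp'_z\xi$, the definition of $f_0$ gives
\[
F_j(q')\le f_0(\exp'_x\Pi\xi)+\frac{d^2}{2t}\big(1+Ct^{-1/6}|\xi|^2\big),
\]
with equality at $q'=q$. Hence $F_j-\phi\circ X_j$ has a local maximum at $q$, where
\[
\phi(\exp'_z\xi)=df_0(\Pi\xi)+\tfrac12P(\Pi\xi,\Pi\xi)+\big(Ct^{-7/6}d^2+t\big)|\xi|^2.
\]
At $z$ we have $|D\phi|\le Ct^{-1/2}$ and $|D'^2\phi|\le C/t$. The first bound is less than $1/(2\epsilon_j)$ for large $j$, so \eqref{visc} applies. Moreover,
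\[
t^{-7/6}d^2=t^{-1/6}d\cdot\frac dt\le Ct^{1/3}|Df_0|(x).
\]
Using \eqref{change} at $z$, we obtain
\[
\tr'_{\Pi(T_qU_j)}P\ge-\epsilon_j-Ct^{1/6}\big(1+|Df_0|(x)\big).
\]
Applying \eqref{change} once more, now at $x$, proves \eqref{claim}.

\emph{Step 4: conclusion.} Choose $t$ small and then $j$ large, so that $\epsilon_j+Ct^{1/6}\le\tau$. Let $0\le\chi\le1$ be a smooth function with compact support in $W_j$ that equals $1$ on $\{\varrho\ge\sigma_0\}\cap\overline{B_{A/2}(y_j)}$. Then $f=\chi f_1$ satisfies all the hypotheses of Theorem \ref{Liou}, whereas $f(y_j)\ge\frac12$. This is a contradiction.
\end{proof}

Near the point just found, we can run the ABP argument of \cite{Br1} in a single chart.

\begin{lemma}\label{ABP}
There is a constant $c'=c'(n,\Lambda)>0$ such that $\cH^n(U)\ge c'h^{-n}$.
\end{lemma}

\begin{proof}
Let $s$ and $q$ be given by Lemma \ref{reach}. Replace $g$ by $s^{-2}g$ and $u$ by $u/s$. Then $\varrho(q)\ge1$, $u(q)\le\frac1{100}$, and Lemma \ref{touch} holds with $h$ replaced by $sh\le1$. It suffices to bound the rescaled area of $U$ from below by a dimensional constant.

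Take harmonic coordinates $x$ on $B_{3/4}(X(q))$, centered at $X(q)$. Let $U'$ be the compact part of $U$ that is mapped into $\{|x|\le\frac14\}$. For $|a|\le\frac1{16}$, consider
\[
u_a=u+\tfrac12|x-a|^2\qquad\text{on }U'.
\]
We have $u_a(q)\le\frac1{100}+\frac1{512}<\frac9{512}$, while $u_a\ge\frac9{512}$ where $|x|=\frac14$. So $u_a$ attains its minimum at a point $q_a$ with $|x|<\frac14$. Apply Lemma \ref{touch} with $\phi=-\frac12|x-a|^2$. It shows that $q_a\notin\p U$, and that the Hessian of $u_a$ at $q_a$ is nonnegative with trace at most $C(n)$.

At a critical point the Hessian does not depend on the metric. Hence its determinant with respect to the metric induced by the Euclidean metric of the chart is also at most $C(n)$. Let $\nabla^0$ denote the gradient in that metric, and define
\[
\Phi(q',\xi)=x(q')+\nabla^0u(q')+\xi
\]
on the Euclidean normal bundle of $U'$. Since $q_a$ is critical for $u_a$, we have $a=\Phi(q_a,\xi_a)$ for a normal vector $\xi_a$ with $|\xi_a|\le1$. The Jacobian of $\Phi$ at $(q_a,\xi_a)$ is the determinant just estimated. By the area formula, the volume of $\{|a|\le\frac1{16}\}$ is at most $C(n)\cH^n(U)$.
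\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Lemma \ref{ABP} and $b\le1+|H|$,
\begin{equation}\label{isoU}
\big(\cH^n(U)\big)^{\frac{n-1}n}\le\Theta h\,\cH^n(U)\le\Theta\left(\cH^{n-1}(\p U)+\int_U(|H|+1)\right).
\end{equation}
Since $t\mapsto t^{(n-1)/n}$ is subadditive, \eqref{isoU} also holds for disconnected $U$.

Suppose first that $f$ is smooth and vanishes near $\p M$. For almost every $t>0$, we may apply \eqref{isoU} to $U=\{f\ge t\}$. By Minkowski's integral inequality,
\[
\left(\int_Mf^{\frac n{n-1}}\right)^{\frac{n-1}n}\le\int_0^\infty\big(\cH^n(\{f\ge t\})\big)^{\frac{n-1}n}dt,
\]
and the co-area formula gives \eqref{MSloc}. The inequality extends to Lipschitz functions that vanish near $\p M$ by mollifying $(f-\epsilon)_+$. In general, multiply $f$ by $\min\{1,(d_M(\cdot,\p M)/\epsilon-1)_+\}$ and let $\epsilon\to0$. The gradient of this factor produces the term $\int_{\p M}f$.
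\end{proof}

\section{Applications to manifolds with Ricci curvature bounds}

\begin{proof}[Proof of Theorem \ref{main}]
Multiply the metric by $4$. By Theorem \ref{codim4} and the Bishop--Gromov theorem, every point of the support of $f$ is then $\Lambda$-admissible, with $\Lambda$ depending only on $n,\kappa,v$. Now apply Theorem \ref{general} and scale back.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global} and Corollary \ref{iso}]
We claim that there is a constant $C$, depending only on the stated quantities, such that
\begin{equation}\label{all}
\cH^m(Z_\sigma\cap B_R(x))\le C\sigma^4R^{m-4}\qquad\text{for all }x\in N,\ 0<\sigma\le R<\infty.
\end{equation}
In case (i), this is Theorem \ref{codim4}. In case (ii), Theorem \ref{codim4} gives \eqref{all} whenever $d(x,p)\ge4R$. Otherwise $B_R(x)\subset B_{5R}(p)$. The ball $B_{4\sigma}(p)$ has volume at most $C\sigma^m$. For $k\ge0$, the annulus $B_{2^{k+3}\sigma}(p)\setminus B_{2^{k+2}\sigma}(p)$ is covered by a bounded number of balls of radius $2^k\sigma$ centered in it. By the case already treated, its intersection with $Z_\sigma$ has volume at most $C\sigma^4(2^k\sigma)^{m-4}$. Since $m\ge5$, summing over the annuli that meet $B_{5R}(p)$ proves \eqref{all}.

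Thus, for every $L>0$, all points of $(N,L^{-2}g)$ are $\Lambda$-admissible with $\Lambda$ independent of $L$. In terms of $g$, Theorem \ref{general} reads
\[
\left(\int_Mf^{\frac n{n-1}}\right)^{\frac{n-1}n}\le\Theta\left(\int_M\big(|\nabla f|+|H|f+L^{-1}f\big)+\int_{\p M}f\right).
\]
Letting $L\to\infty$ gives \eqref{MS}, and the choice $f=1$ gives Corollary \ref{iso}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scal}]
If $\ell$ is infinite at some point, then $N$ is Ricci-flat and Theorem \ref{global} applies. Otherwise $\ell$ is a positive $1$-Lipschitz function. By Vitali's covering lemma, there are finitely many points $x_i$, with $\ell_i=\ell(x_i)$, such that the balls $B_{\ell_i/100}(x_i)$ are disjoint and the balls $B_{\ell_i/20}(x_i)$ cover the support of $f$. The balls $B_{\ell_i/10}(x_i)$ have bounded overlap by volume doubling. Hence there are Lipschitz functions $\chi_i\ge0$ supported in these balls, with $|D\chi_i|\le C(n)/\ell_i$ and with sum $1$ on the support of $f$.

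On $B_{\ell_i}(x_i)$ we have $0\le\Ric\le\mathrm{Scal}\le\ell_i^{-2}$. So Theorem \ref{main} applies to $\chi_if$ in the metric $4\ell_i^{-2}g$, with a constant depending only on $n,v$. We scale back and sum over $i$. Since $\ell$ is comparable to $\ell_i$ on the support of $\chi_i$, the result follows.
\end{proof}

We close with an isoperimetric inequality that applies to closed Einstein manifolds, uniformly along non-collapsed degenerations.

\begin{corollary}
Suppose that $|\Ric|\le n\kappa^2$ on $N$ and that $\cH^{n+1}(B_1(x))\ge v$ for all $x\in N$. Let $\Theta$ be the constant of Theorem \ref{main}. Then every compact immersed hypersurface $M$ with $\cH^n(M)\le(2\Theta)^{-n}$ satisfies
\[
\big(\cH^n(M)\big)^{\frac{n-1}n}\le2\Theta\left(\cH^{n-1}(\p M)+\int_M|H|\right).
\]
\end{corollary}

\begin{proof}
Take $f=1$ in \eqref{MSloc}. By the area assumption, the term $\Theta\cH^n(M)$ is at most half of the left side.
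\end{proof}

\end{document}
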